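\documentclass[11pt,twoside,reqno]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\T{{\mathbb T}}
\def\EE{{\mathcal E}}
\def\HH{{\mathcal H}}
\def\E{{\mathbf E}}
\def\L{\Lambda}
\def\l{\lambda}
\def\e{\varepsilon}
\def\sm{\setminus}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\def\ms{\medskip}
\def\no{\noindent}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Completeness of exponentials with stationary frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a finite positive measure on $\R^d$ and let $\L\subset\R^d$ be a stationary point process. We find a necessary and sufficient condition for the exponentials with frequencies in $\L$ to be almost surely complete in $L^2(\mu)$. If $\L$ has a trivial tail, as Poisson and determinantal processes do, the condition is that the set where the density of $\mu$ is positive has volume at most the intensity of $\L$. Nothing is assumed about $\mu$, and the critical case is included.

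We deduce a solution to the type and gap problems for stationary measures, in every dimension and for every compact set of frequencies. We also obtain a completeness theorem of Beurling--Malliavin type for individual sets in $\R^d$.
\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Completeness of exponentials}
For $x\in\R^d$ and $\L\subset\R^d$ put
$$e_x(\xi)=e^{2\pi i x\cdot\xi},\qquad \EE_\L=\{e_\l\ |\ \l\in\L\}.$$
Given a finite positive measure $\mu$ on $\R^d$, when is $\EE_\L$ complete in $L^2(\mu)$? In the language of prediction theory, the question is whether a stationary Gaussian field with spectral measure $\mu$ is determined by its values on $\L$.

\ms\no Two cases on the line are well understood. Beurling and Malliavin \cite{BM1,BM2} found the critical length when $\L$ is arbitrary and $\mu$ is Lebesgue measure on an interval. Poltoratski \cite{Type} found it when $\mu$ is arbitrary and $\L$ is an interval. The latter is the type problem of Wiener, Kolmogorov and Krein.

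\ms\no Both solutions need the interval. For a union of two intervals, or in dimension two, there are new obstacles. One is arithmetic: $\EE_\Z$ is incomplete on suitable sets of arbitrarily small measure. Another is instability: Landau \cite{Landau64} found small perturbations of $\Z$ that are complete on sets of arbitrarily large measure.

\subsection{Stationary frequencies}
We study the general problem, with arbitrary $\mu$ and $d$, for a random set $\L$ whose law is invariant under translations. Throughout the paper
\begin{equation}\label{decomp}
\mu=w\,d\xi+\mu_s,\qquad S=\{w>0\},
\end{equation}
where $\mu_s$ is singular. The mean number of points of $\L$ per unit volume is denoted by $\rho$.

\ms\no It turns out that every obstruction other than a count of dimensions is visible from infinity. It comes from a set that can be recovered from $\L$ after any finite part of $\L$ is erased. Theorem \ref{main} turns this into a criterion valid for all ergodic point processes. If the tail $\sigma$-field of $\L$ is trivial, the criterion becomes
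\begin{equation}\label{law}
\EE_\L\ \text{ is almost surely complete in } L^2(\mu)\quad\Longleftrightarrow\quad |S|\leqslant\rho .
\end{equation}
The size of $w$, the shape of $S$ and the measure $\mu_s$ play no role. The same is true in discrete time. For instance, suppose that each value of a stationary Gaussian sequence is kept independently with probability $p$. The lost values can be recovered exactly if and only if $|S|\leqslant p$.

\subsection{The type and gap problems}
Exchanging the roles of the two variables, one obtains the type problem for an arbitrary compact set of frequencies $K\subset\R^d$. Theorem \ref{type} solves it for stationary measures, made finite by a radial weight. The answer depends only on the support of the measure, so it also solves the gap problem. If the support is a point process with a trivial tail, then $\EE_K$ is complete if and only if $|K|\geqslant\rho$.

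\subsection{Known results}
Lloyd \cite{Lloyd} solved the completeness problem for an arbitrary $\mu$ and $\L=\Z$. Independent perturbations of $\Z$ were studied on an interval by Seip and Ulanovskii \cite{SU} and by Chistyakov and Lyubarskii \cite{CL}.

\ms\no Ghosh \cite{Ghosh} proved that the sine process is complete on an interval of critical length. Bufetov, Qiu and Shamov \cite{BQS}, following Lyons \cite{Lyons} in the discrete case, proved that a determinantal process with a projection kernel is a uniqueness set for the range of that projection. In these critical results the process is tied to the space.

\ms\no For general spectra, completeness has been established for specially constructed sets. Olevskii and Ulanovskii \cite{OU11} built, for each $S\subset\R$ of finite measure, a complete system of density $|S|$. Single sets that serve all bounded, or all compact, spectra of small enough measure appear in \cite{OU08,MM}. Recently Bertolini, Florit-Simon, Liehr and Taylor \cite{BFLT} found quasicrystals of density one that serve all measurable $S$ with $|S|<1$, also in several variables.

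\subsection{Approach and scope of the paper}
We replace the counting of zeros by the von Neumann dimension of a stationary random subspace, see \cite{Luck}. Related trace arguments go back to Landau \cite{Landau67} and to Ramanathan and Steger \cite{RS}.

\ms\no On an interval one can divide an entire function by a linear factor, so that an incomplete system of exponentials is minimal. We use multiplication by trigonometric polynomials with very small frequencies instead. It changes the spectrum by a set of small measure, and therefore changes dimensions only slightly. The resulting formula \eqref{formula} has the form of the deficiency version of Hall's marriage theorem \cite{Ore}. A finite analogue of \eqref{law} is the theorem that Reed--Muller codes achieve capacity on the erasure channel \cite{KKM}, whose proof is different.

\ms\no The limits of the results should be stated. They do not decide completeness for every individual pair $\L,\mu$; for individual sets we prove only a sufficient condition, theorem \ref{individual}. Also, theorem \ref{main} reduces a process to its tail, so it gives no information on a process that is determined by its tail, such as a lattice or a quasicrystal.

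\subsection{Contents}
\begin{itemize}
\item Section \ref{prelim} introduces deficiency and tail sets.
\item Section \ref{results} contains the statements of the main results.
\item Section \ref{classical} relates them to earlier theorems and gives examples.
\item Section \ref{lemmas} develops the dimension theory and other lemmas.
\item Section \ref{proofs} contains the main proofs.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We write $\hat\nu(x)=\int\overline{e_x}\,d\nu$ and $PW_S=\{\hat h\ |\ h\in L^2(S)\}$. The closed span of $\EE_X$ in $L^2(\mu)$ is denoted by $[X]_\mu$, and by $[X]_S$ if $\mu$ is Lebesgue measure on $S$. Note that
\begin{equation}\label{mono}
\nu\leqslant C\mu,\quad e_x\notin[X]_\nu\qquad\Longrightarrow\qquad e_x\notin[X]_\mu .
\end{equation}
A system is \textit{minimal} if none of its elements lies in the closed span of the others. We put $Q=[0,1)^d$ and $B_R=\{|x|\leqslant R\}$.

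\subsection{Stationary sets and deficiency}
All random objects live on a probability space with an ergodic measure-preserving action $\theta_x$ of $\R^d$. A \textit{stationary set} is a random closed set with $Z(\theta_x\omega)=Z(\omega)-x$. Stationary Radon measures are defined in the same way. The \textit{intensity} of $Z$ is
$$\rho(Z)=\E\,\#(Z\cap Q)\in[0,\infty].$$
A \textit{point process} is a stationary set with $0<\rho(Z)<\infty$. Completeness of $\EE_Z$ in $L^2(\mu)$ is an invariant event, so its probability is $0$ or $1$.

\ms\no For a closed set $Z$ and a set $S$ of finite measure let
$$N_S(Z)=\{f\in PW_S\ |\ f=0\text{ on }Z\}.$$
The diagonal of the reproducing kernel of this space is
$$k_Z(x)=\dist^2_{L^2(S)}\big(e_x,[Z]_S\big)=\sup\{|f(x)|^2\ |\ f\in N_S(Z),\ \|f\|_2\leqslant1\}.$$
If $Z$ is stationary, we define its \textit{deficiency} on $S$ as
$$\Delta_Z(S)=\E\,k_Z(0).$$
This is the mean square error made in reconstructing a field with spectral density $1_S$ from its values on $Z$. It vanishes if and only if $\EE_Z$ is almost surely complete in $L^2(S)$. Clearly $\Delta_\emptyset(S)=|S|$ and $\Delta_{\R^d}(S)=0$.

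\subsection{Tail sets}\ 

\ms\no\textbf{Key example:}
\textit{Keep each point of $\Z^d$ independently with probability $p>0$ and translate the result by a vector $u$ uniformly distributed in $Q$. The process obtained is stationary. The lattice $\Z^d+u$ can be recovered from it after any finite number of points have been added or removed.}

\ms\no\textbf{Main Definition:}
Let $\L$ be a point process. A \textit{tail set} of $\L$ is a set $Z=Z(\L)$, where $\Gamma\mapsto Z(\Gamma)$ is a Borel map from locally finite sets to closed sets such that
$$Z(\Gamma+x)=Z(\Gamma)+x,\qquad Z(\Gamma')=Z(\Gamma)\ \text{ if }\ \Gamma\triangle\Gamma'\text{ is finite}.$$
Closed sets carry the Fell topology, that is, the topology of local Hausdorff convergence.

\ms\no A tail set is stationary, and it is measurable with respect to the tail $\sigma$-field $\bigcap_R\sigma(\L\sm B_R)$. If this $\sigma$-field is trivial, then a tail set is almost surely a constant translation invariant set. In that case \textit{the only tail sets are $\emptyset$ and $\R^d$}. Poisson processes and, more generally, processes with a finite range of dependence have trivial tails. So do determinantal processes with Hermitian kernels \cite{Lyons,Osada,BQS}.

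\section{Main Results}\label{results}

In this section $\mu$ is a finite positive measure on $\R^d$ and $S,\mu_s$ are as in \eqref{decomp}, unless stated otherwise. The proofs are given in section \ref{proofs}.

\subsection{Main Theorem}

\begin{thm}\label{main}
Let $\L\subset\R^d$ be a point process. Then $\EE_\L$ is almost surely complete in $L^2(\mu)$ if and only if $|S|<\infty$ and every tail set $Z$ of $\L$ satisfies the following two conditions:

\ms\no 1) $\Delta_Z(S)\leqslant\rho(\L\sm Z)$;

\ms\no 2) if $\L\subset Z$ almost surely, then $\EE_Z$ is almost surely complete in $L^2(\mu_s)$.

\ms\no Moreover, for every set $S$ of finite measure,
\begin{equation}\label{formula}
\Delta_\L(S)=\sup_Z\big[\Delta_Z(S)-\rho(\L\sm Z)\big],
\end{equation}
where the supremum is taken over the tail sets of $\L$.
\end{thm}

\subsection{Processes with a trivial tail}

\begin{thm}\label{trivial}
Let $\L\subset\R^d$ be a point process of intensity $\rho$ with a trivial tail.

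\ms\no I) If $|S|\leqslant\rho$, then almost surely $\EE_\L$ is complete in $L^2(\mu)$.

\ms\no II) If $|S|>\rho$, then almost surely $\EE_\L$ is incomplete and minimal in $L^2(\mu)$.

\ms\no For every set $S$ of finite measure, $\Delta_\L(S)=\max(|S|-\rho,0)$.
\end{thm}

\no In particular, a field with singular spectrum is determined by a Poisson sample of any positive intensity. A field whose spectral density is positive almost everywhere is not determined by any Poisson sample, however fast the density decays.

\subsection{The type problem in $\R^d$}

\begin{thm}\label{type}
Let $\sigma\ne0$ be a stationary Radon measure on $\R^d$, let $\L=\supp\sigma$ and $\rho=\rho(\L)\in(0,\infty]$. Let $W\geqslant0$ be a Lipschitz function on $[0,\infty)$ such that
$$\int_0^\infty\frac{W(t)\,dt}{1+t^2}<\infty$$
and the measure $\mu=e^{-W(|x|)}\sigma$ is almost surely finite. For a compact set $K\subset\R^d$ the following are equivalent:

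\ms\no 1) almost surely $\EE_K$ is complete in $L^2(\mu)$;

\ms\no 2) almost surely $\L$ carries no nonzero finite measure $\nu$ with $\hat\nu=0$ on $K$;

\ms\no 3) $\rho<\infty$ and $\rho(\L\cap Z)\leqslant|K|-\Delta_Z(K)$ for every tail set $Z$ of $\L$.

\ms\no If these conditions fail, then $\EE_K$ is almost surely incomplete. If $\rho<\infty$ and $\L$ has a trivial tail, then 3) says that $|K|\geqslant\rho$.
\end{thm}

\no If $\E\,\sigma(Q)<\infty$, one can take $W(t)=(d+1)\log(1+t)$. No lower bound on the masses or on the distances between the atoms is required. If $\sigma$ is not discrete, then $\rho=\infty$ and no compact $K$ gives a complete system.

\subsection{Prediction from the past}
On the line, half of the sample is enough, and only the \textit{left tail} $\bigcap_t\sigma(\L\cap(-\infty,t))$ has to be trivial.

\begin{thm}\label{past}
Let $\L\subset\R$ be a point process of intensity $\rho$ with a trivial left tail. The system $\EE_{\L\cap(-\infty,0)}$ is almost surely complete in $L^2(\mu)$ if $|S|<\rho$, and almost surely incomplete if $|S|>\rho$.

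The same holds for a $\Z$-stationary random subset of $\Z$ with density $\rho>0$ and a trivial left tail, provided that $\mu$ is carried by $[0,1)$.
\end{thm}

\no Here the critical case does depend on $w$. For $\L=\Z$ it is decided by Szeg\H o's theorem.

\subsection{Individual sets}
Let $\{Q_n\}$ be disjoint cubes with sides $r_n\to\infty$, and put $R_n=\sup_{Q_n}|x|$. We call the sequence \textit{long} if
$$\sum_n(r_n/R_n)^{d+1}=\infty .$$
For $d=1$ this is the condition of Beurling and Malliavin. We say that a closed set $X$ has \textit{limit} $\L$ along $\{Q_n\}$ if the random sets $X-x$, with $x$ uniformly distributed in $Q_n$, converge in law to $\L$.

\begin{thm}\label{individual}
Suppose that $X\subset\R^d$ has a stationary limit $\L$ along a long sequence of cubes. Let $K$ be a compact set such that $\Delta_\L(U)=0$ for some compact neighborhood $U$ of $K$. Then $\EE_X$ is complete in $C(K)$, and hence in $L^2(\mu)$ for every finite $\mu$ carried by $K$.

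In particular, if $\L$ is a point process of intensity $\rho$ with a trivial tail, this holds for all compact $K$ with $|K|<\rho$.
\end{thm}

\section{Classical results and further corollaries}\label{classical}

\subsection{Lloyd's theorem and missing data}
Lloyd \cite{Lloyd} showed that $\EE_\Z$ is complete in $L^2(\mu)$ exactly when $\mu$ is carried by a set whose integer translates are disjoint. The next statement describes what happens when some of the samples are lost.

\begin{thm}\label{lattice}
Let $\L_0$ be a random subset of $\Z^d$, stationary under $\Z^d$, with density $p>0$ and a trivial tail. Then $\EE_{\L_0}$ is almost surely complete in $L^2(\mu)$ if and only if $\EE_{\Z^d}$ is complete in $L^2(\mu)$ and $|S|\leqslant p$. For a measure on $\T^d$ the condition is just $|S|\leqslant p$.
\end{thm}

\begin{proof}
Put $\L=\L_0+u$, where $u$ is independent of $\L_0$ and uniform in $Q$. Translation does not affect completeness. The first condition is obviously necessary, and the second is condition 1) of theorem \ref{main} for $Z=\emptyset$.

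Suppose that both hold. A tail set of $\L$ has the form $Z=Z_0+u$, where $Z_0=Z(\L_0)$ is almost surely a constant $\Z^d$-periodic set. If $Z_0\supset\Z^d$, then $\EE_Z$ is complete in $L^2(\mu)$, and 1) and 2) follow from lemma \ref{split} below. Otherwise $Z$ misses $\L$. Then 2) is void and $\Delta_Z(S)\leqslant|S|\leqslant p=\rho(\L\sm Z)$.
\end{proof}

\begin{rem}
The exceptional event must depend on $\mu$. By \cite[Theorem 2.5]{OU08}, a random set of integers almost surely fails to be complete on all measurable sets of subcritical measure simultaneously.
\end{rem}

\subsection{Determinantal processes}
Let $A\subset\R^d$ have finite positive measure, and let $\L$ be the determinantal process defined by the projection onto $PW_A$. It has intensity $|A|$ and a trivial tail. By theorem \ref{trivial}, $\EE_\L$ is almost surely complete in $L^2(\mu)$ if and only if $|S|\leqslant|A|$. For $\mu=1_A\,d\xi$ this is the translation invariant case of the theorem in \cite{BQS}, which contains Ghosh's theorem \cite{Ghosh}. Thus the relation between the kernel and the space is not needed; only the volumes matter.

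\subsection{Perturbed lattices}

\begin{thm}\label{perturbed}
Let $\L_0=\{n+\eta_n\ |\ n\in\Z^d\}$, where $\eta_n$ are independent and identically distributed, with an absolutely continuous law. Suppose that $\mu_s$ has compact support. Then $\EE_{\L_0}$ is almost surely complete in $L^2(\mu)$ if and only if $|S|\leqslant1$.
\end{thm}

\begin{proof}
Put $\L=\L_0+u$ as above. Necessity follows by taking $Z=\emptyset$. Let $|S|\leqslant1$. By Kolmogorov's zero-one law, each tail set is $Z=Z_0+u$ with a constant $Z_0$. If $|Z_0|=0$, then $Z$ almost surely misses $\L$, so 1) holds and 2) is void. If $|Z_0|>0$, then no nonzero entire function vanishes on $Z$. This gives 2), and also $\Delta_Z(S\cap B_R)=0$ for all $R$. By \eqref{lip} below, $\Delta_Z(S)=0$.
\end{proof}

\subsection{The theorems of Beurling--Malliavin and Poltoratski at the endpoint}
For an interval no hypothesis on the tail is needed.

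\begin{thm}\label{interval}
Let $\L\subset\R$ be any point process of intensity $\rho$ and let $I$ be a compact interval. Then $\Delta_\L(I)=\max(|I|-\rho,0)$. In particular, $\EE_\L$ is almost surely complete in $L^2(I)$ if and only if $|I|\leqslant\rho$. For a measure $\mu$ as in theorem \ref{type} with support $\L$, the system $\EE_I$ is almost surely complete in $L^2(\mu)$ if and only if $|I|\geqslant\rho$.
\end{thm}

\begin{proof}
We have $\Delta_\L(I)\geqslant|I|-\rho$ by \eqref{formula}. If $\Delta_\L(I)>0$, then almost surely some nonzero $f\in PW_I$ vanishes on $\L$. Dividing $f$ by a suitable power of $z-\l$, for each $\l\in\L$, we see that $\EE_\L$ is minimal. Then $\Delta_\L(I)=|I|-\rho$ by the case of equality in \eqref{add} below. The last statement follows from \eqref{rank}.
\end{proof}

\no In the normalization of \cite{Type}, such a measure has type $2\pi\rho$, and the infimum in the definition of the type is attained.

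\subsection{Normal sets}
Suppose that the indicator of $X\subset\N$ is a normal binary sequence, for instance Champernowne's. Along the intervals $[2^n,2^{n+1})$ the limit of $X$ is the process from the key example, with $p=1/2$. By theorems \ref{individual} and \ref{lattice}, \textit{the Fourier coefficients of a nonzero measure on $\T$ whose support has measure less than $1/2$ cannot all vanish on $X$.}

\subsection{Mixing is not enough}
Let $F$ be the real stationary Gaussian process with spectral density $1_A$, where $A=\{L\leqslant|\xi|\leqslant L+1\}$ and $L>3$. Its zero set $\L$ is mixing, and by the Kac--Rice formula its intensity exceeds $2L$. If $\varphi\neq0$ is a Schwartz function in $PW_{[-1,1]}$, then $F\varphi$ vanishes on $\L$ and belongs to $PW_S$ with $S=A+[-1,1]$. Since $|S|=6<2L$, the equivalence \eqref{law} fails. Hence triviality of the tail in theorem \ref{trivial} cannot be replaced with mixing.

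\section{Proofs: Auxiliary Statements}\label{lemmas}

\subsection{Dimension}
By a \textit{module} we mean a finite direct sum $\HH$ of spaces $L^2(\sigma)$, where each $\sigma$ is a stationary Radon measure. Examples are $L^2(\R^d)$ and $\ell^2(\L)$. The translation $U_xf=f(\cdot-x)$ maps $\HH(\theta_x\omega)$ unitarily onto $\HH(\omega)$.

\ms\no We also use the spaces $L^2(\mu)$ with non-random finite $\mu$. They are not modules, and on them we put $U_xh=e_xh$. The unitary map
\begin{equation}\label{J}
L^2(w\,d\xi)\to PW_S\subset L^2(\R^d),\qquad h\mapsto\widehat{h\sqrt w},
\end{equation}
intertwines the two actions.

\ms\no A measurable random bounded operator between such spaces is \textit{covariant} if $T(\omega)U_x=U_xT(\theta_x\omega)$. A random closed subspace $V$ is covariant if the projection $P_V$ is. A family of vectors indexed by a stationary set is covariant if $v_\l(\omega)=U_xv_{\l-x}(\theta_x\omega)$. Closed spans, kernels, orthogonal complements and polar decompositions preserve measurability and covariance. For a covariant subspace $V$ of a module put
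$$\dim V=\E\,\|P_V1_Q\|_{HS}^2\in[0,\infty],$$
where $1_Q$ acts by multiplication and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. The next lemma is standard. We include its proof for completeness.

\begin{lem}\label{dimension}
I) The dimension is additive on orthogonal sums, and $\dim V=0$ only if $V=0$ almost surely. Moreover,
$$\dim PW_S=|S|,\qquad \dim N_S(Z)=\Delta_Z(S),\qquad \dim L^2(\sigma)=\rho(\supp\sigma).$$

\no II) If $T$ is a covariant operator from $V$ to a module, then
$$\dim V=\dim\ker T+\dim\overline{TV}.$$

\no III) If $S_0\subset S$ have finite measure and $Z$ is a stationary set, then
\begin{equation}\label{lip}
\Delta_Z(S_0)\leqslant\Delta_Z(S)\leqslant\Delta_Z(S_0)+|S\sm S_0| .
\end{equation}
\end{lem}

\begin{proof}
I) The number $\|P_V1_Q\|^2_{HS}$ is the trace of $1_QP_V1_Q$, which gives additivity. If it vanishes almost surely, then by covariance $P_V1_{Q+n}=0$ almost surely for all $n\in\Z^d$, so $V=0$. For $V=N_S(Z)$ the trace is $\int_Qk_Z(x)\,dx$, whose mean is $\Delta_Z(S)$. Taking $Z=\emptyset$ gives $\dim PW_S$. For $V=L^2(\sigma)$ the trace is the usual dimension of $L^2(\sigma|_Q)$. If either its mean or $\rho(\supp\sigma)$ is finite, then $\sigma$ is a locally finite sum of atoms and the two numbers coincide.

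II) Let $J$ be the partial isometry in the polar decomposition of $TP_V$. By stationarity,
$$\E\|J1_Q\|_{HS}^2=\sum_{n\in\Z^d}\E\|1_{Q+n}J1_Q\|_{HS}^2=\sum_{n\in\Z^d}\E\|1_QJ1_{Q-n}\|_{HS}^2=\E\|J^*1_Q\|_{HS}^2 .$$
The left-hand side is $\dim(V\ominus\ker T)$ and the right-hand side is $\dim\overline{TV}$.

III) Apply II) to the projection of $N_S(Z)$ into $PW_{S\sm S_0}$. Its kernel is $N_{S_0}(Z)$.
\end{proof}

\subsection{Covariant families}
We order $\R^d$ lexicographically. This order is invariant under translations.

\begin{lem}\label{family}
Let $\Gamma$ be a stationary set of finite intensity, $(v_\l)_{\l\in\Gamma}$ a covariant family and $V_0$ a covariant subspace. Let $V$ be the closed span of $V_0$ and all the $v_\l$.

\ms\no I) In a module, $\dim V\leqslant\dim V_0+\rho(\Gamma)$.

\ms\no II) Suppose that no $v_\l$ lies in the closed span of $V_0$ and the preceding vectors. Then, both in a module and in $L^2(\mu)$, there is a covariant isometry from $\ell^2(\Gamma)$ into $V\ominus V_0$. In a module it follows that $\dim V=\dim V_0+\rho(\Gamma)$.
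\end{lem}

\begin{proof}
I) Projecting the $v_\l$ onto $V_0^\perp$, we may assume that $V_0=0$. Let $v_\l^n$ be the restriction of $v_\l$ to $\l+B_n$, and let $V_n$ be the closed span of these restrictions. Put
$$T\delta_\l=\frac{v^n_\l}{(1+\|v_\l\|)\,\#(\Gamma\cap(\l+B_{2n}))}.$$
A point of $\l+B_n$ belongs to at most $\#(\Gamma\cap(\l+B_{2n}))$ of the balls $\l'+B_n$. By the Cauchy--Schwarz inequality, $T$ extends to a covariant contraction on $\ell^2(\Gamma)$. Its range is dense in $V_n$, so $\dim V_n\leqslant\rho(\Gamma)$.

For each $v\in V$ we have $P_{V_n}v\to v$. Taking $v=P_Vf$, we get
$$\|v\|^2=\lim\langle P_{V_n}f,v\rangle\leqslant\|v\|\liminf\|P_{V_n}f\|.$$
Thus $\|P_Vf\|\leqslant\liminf\|P_{V_n}f\|$ for all $f$. Fatou's lemma gives $\dim V\leqslant\liminf\dim V_n\leqslant\rho(\Gamma)$.

II) Let $u_\l$ be the normalized component of $v_\l$ orthogonal to $V_0$ and to all the preceding vectors. The $u_\l$ form a covariant orthonormal family in $V\ominus V_0$, and $\delta_\l\mapsto u_\l$ is the required isometry. The equality follows from I) and lemma \ref{dimension}.
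\end{proof}

\no The space $PW_S\ominus N_S(X)$ is the image of $[X]_S$ under the Fourier transform. If $X$ is stationary, its dimension is $|S|-\Delta_X(S)$. Hence for a point process $\L$ and any stationary set $Z$,
\begin{equation}\label{add}
\Delta_{Z\cup\L}(S)\geqslant\Delta_Z(S)-\rho(\L\sm Z).
\end{equation}
Equality holds if almost surely $e_\l\notin[(Z\cup\L)\sm\{\l\}]_S$ for all $\l\in\L\sm Z$.

\subsection{The singular part and the density}

\begin{lem}\label{singular}
Let $\nu$ be a finite positive singular measure. Every covariant operator $A$ from a module $\HH$ to $L^2(\nu)$ is almost surely zero.
\end{lem}

\begin{proof}
The norm of $A$ is an invariant random variable, so we may assume that $\|A\|\leqslant1$. Let $\varphi$ be a random vector in $1_Q\HH$ with $\|\varphi\|\leqslant1$, and put $g=A\varphi$. The vectors $\varphi_n(\omega)=U_n\varphi(\theta_n\omega)$, $n\in\Z^d$, are orthogonal, and $A\varphi_n=e_n\,g(\theta_n\omega)$.

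Let $q$ be an integer translate of $Q$. By Bessel's inequality,
$$\sum_n|\langle A\varphi_n,1_q\rangle|^2\leqslant\|A^*1_q\|^2\leqslant\nu(q).$$
Taking expectations and using stationarity in each term, we obtain
$$\E\sum_{n\in\Z^d}\Big|\int_qe_n\,g\,d\nu\Big|^2\leqslant\nu(q).$$
Thus, almost surely, the singular measure $g\nu|_q$ has square summable Fourier coefficients, and so it is zero. Since $q$ is arbitrary, $g=0$. Letting $\varphi$ run over a countable total family, we get $A1_Q=0$. By covariance $A=0$.
\end{proof}

\begin{lem}\label{split}
Let $Z$ be a stationary set and let $\mu$ be as in \eqref{decomp}, with $|S|<\infty$. Then $\EE_Z$ is almost surely complete in $L^2(\mu)$ if and only if $\Delta_Z(S)=0$ and $\EE_Z$ is almost surely complete in $L^2(\mu_s)$.
\end{lem}

\begin{proof}
The projection onto $[Z]_\mu$ is a covariant operator on $L^2(w\,d\xi)\oplus L^2(\mu_s)$. By \eqref{J} and lemma \ref{singular}, its block from the first summand to the second vanishes. Since the projection is self-adjoint, it is block diagonal. Therefore
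$$[Z]_\mu=[Z]_{w\,d\xi}\oplus[Z]_{\mu_s}.$$
The map \eqref{J} sends the orthogonal complement of $[Z]_{w\,d\xi}$ to
$$N=\{\hat g\ |\ g\in L^2(S),\ \widehat{g\sqrt w}=0\text{ on }Z\}.$$
Put $S_n=\{1/n\leqslant w\leqslant n\}$. The map $\hat g\mapsto\widehat{g\sqrt w}$ is a covariant isomorphism of $N\cap PW_{S_n}$ onto $N_{S_n}(Z)$. As in the proof of \eqref{lip}, it follows that
$$\Delta_Z(S_n)\leqslant\dim N\leqslant\Delta_Z(S_n)+|S\sm S_n|.$$
Letting $n\to\infty$, we get $\dim N=\Delta_Z(S)$.
\end{proof}

\subsection{A substitute for division}
Given positive numbers $t_k\to0$, put $T_k=t_k\{0,1,\dots,k\}^d$. For a finite positive measure $\nu$ define
$$\nu^*=\sum_{k\geqslant1}\frac{2^{-k}}{\#T_k}\sum_{t\in T_k}\nu(\cdot-t).$$
If $\nu$ is singular, then so is $\nu^*$.

\begin{lem}\label{multiply}
Suppose that $e_x\notin[X]_\nu$, and let $F$ be a finite set not containing $x$. Then $e_x\notin[X\cup F]_{\nu^*}$.
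\end{lem}

\begin{proof}
There is $h\in L^2(\nu)$ such that $f=\widehat{h\nu}$ vanishes on $X$ and $f(x)\ne0$. Choose $k\geqslant\max(\#F,1)$ so that $t_k|x-y|<1$ for all $y\in F$. For each $y\in F$ choose a coordinate $j(y)$ in which $y$ differs from $x$, and put
$$p(z)=\prod_{y\in F}\Big(e^{-2\pi it_kz_{j(y)}}-e^{-2\pi it_ky_{j(y)}}\Big).$$
Then $pf$ vanishes on $X\cup F$ but not at $x$. It is the Fourier transform of a linear combination of translates of $h\nu$ by elements of $T_k$. The measure $\nu^*$ dominates a positive multiple of each corresponding translate of $\nu$. Hence the combination equals $h'\nu^*$ with $h'\in L^2(\nu^*)$.
\end{proof}

\no Let $|S|<\infty$ and $\e>0$. Since translation is continuous in $L^1$, the numbers $t_k$ can be chosen so that
$$\sum_k\sum_{t\in T_k}|S\triangle(S+t)|<\e .$$
With this choice the sets
\begin{equation}\label{Spm}
S^-=\bigcap_k\bigcap_{t\in T_k}(S-t),\qquad S^+=\bigcup_k(S+T_k)
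\end{equation}
satisfy $S^-\subset S\subset S^+$, and each differs from $S$ by a set of measure less than $\e$. If $\nu$ is Lebesgue measure on $S^-$, then $\nu^*\leqslant1_S\,d\xi$.

\subsection{An extremal tail set}
For a finite positive measure $\nu$ and a locally finite set $\Gamma$ define
$$Z_\nu(\Gamma)=\{x\ |\ e_x\in[\Gamma\sm B_R]_\nu\text{ for all }R\}.$$

\begin{lem}\label{base}
For a point process $\L$, the set $Z=Z_\nu(\L)$ is a tail set and $[Z\cup\L]_\nu=[\L]_\nu$. For every $\l\in\L\sm Z$,
$$e_\l\notin[(Z\cup\L)\sm\{\l\}]_{\nu^*}.$$
\end{lem}

\begin{proof}
The set $Z_\nu(\Gamma)$ is the zero set of the function
$$\sum_{R\in\N}2^{-R}\dist\big(e_x,[\Gamma\sm B_R]_\nu\big),$$
which is continuous in $x$ and Borel in $\Gamma$. Hence it is closed and depends on $\Gamma$ in a Borel way. It is unaffected by finite changes of $\Gamma$. It commutes with translations because multiplication by a character is unitary and every bounded set lies in some $B_R$. The equality of the spans is immediate from the definition.

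If $\l\in\L\sm Z$, then for some $R$,
$$e_\l\notin[\L\sm B_R]_\nu=[Z\cup(\L\sm B_R)]_\nu .$$
Apply lemma \ref{multiply} with $X=Z\cup(\L\sm B_R)$ and $F=(\L\cap B_R)\sm\{\l\}$.
\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{Proof of theorem \ref{main}}\ 

\ms\no I) We begin with \eqref{formula}. Since $\Delta_\L\geqslant\Delta_{Z\cup\L}$, the inequality $\geqslant$ follows from \eqref{add}.

For the opposite inequality fix $\e>0$, define $S^-$ by \eqref{Spm}, and let $\nu$ be Lebesgue measure on $S^-$. Put $Z=Z_\nu(\L)$. Since $\nu^*\leqslant1_S\,d\xi$, lemma \ref{base} and \eqref{mono} show that equality holds in \eqref{add}. Lemma \ref{base} also gives $\Delta_{Z\cup\L}(S^-)=\Delta_\L(S^-)$. Using \eqref{lip} twice, we obtain
$$\Delta_Z(S)-\rho(\L\sm Z)=\Delta_{Z\cup\L}(S)\geqslant\Delta_{Z\cup\L}(S^-)=\Delta_\L(S^-)\geqslant\Delta_\L(S)-\e .$$
This proves \eqref{formula}. In particular, $\Delta_\L(S)=0$ if and only if 1) holds for all tail sets.

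\ms\no II) Next we show that $\EE_\L$ is almost surely complete in $L^2(\mu_s)$ if and only if 2) holds for all tail sets. Necessity is obvious.

Suppose that 2) holds, and put $\nu=\mu_s$, $t_k=1/k$ and $Z=Z_\nu(\L)$. By lemma \ref{base}, the family $(e_\l)_{\l\in\L\sm Z}$ is minimal in $L^2(\nu^*)$. By lemma \ref{family}, there is a covariant isometry from $\ell^2(\L\sm Z)$ into $L^2(\nu^*)$. Since $\nu^*$ is singular, this isometry is zero by lemma \ref{singular}. Hence $\L\subset Z$ almost surely. Now 2) applies to $Z$, and
$$[\L]_\nu=[Z\cup\L]_\nu=L^2(\nu).$$

\ms\no III) If $|S|<\infty$, the theorem follows from I), II) and lemma \ref{split}. If $|S|=\infty$, choose $S'\subset S$ with $\rho(\L)<|S'|<\infty$. Then $\Delta_\L(S')>0$ by \eqref{add} with $Z=\emptyset$. By lemma \ref{split}, $\EE_\L$ is incomplete in $L^2(1_{S'}w\,d\xi)$, and therefore in $L^2(\mu)$. \hfill$\square$

\subsection{Proof of theorem \ref{trivial}}
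The only tail sets are $\emptyset$ and $\R^d$. For $Z=\R^d$ conditions 1) and 2) of theorem \ref{main} hold trivially. For $Z=\emptyset$ condition 1) reads $|S|\leqslant\rho$ and 2) is void. This proves \eqref{law}, and \eqref{formula} gives the value of $\Delta_\L(S)$.

It remains to prove minimality when $|S|>\rho$. Choose $S'\subset S$ with $\rho<|S'|<\infty$ on which $w\geqslant c>0$. Apply \eqref{Spm} to $S'$, with $\e<|S'|-\rho$, and let $\nu$ be Lebesgue measure on $(S')^-$. Then $\EE_\L$ is incomplete in $L^2(\nu)$. Hence $Z_\nu(\L)\ne\R^d$, and so $Z_\nu(\L)=\emptyset$. By lemma \ref{base}, $\EE_\L$ is minimal in $L^2(\nu^*)$. Since $c\nu^*\leqslant\mu$, it is minimal in $L^2(\mu)$. \hfill$\square$

\subsection{Proof of theorem \ref{type}}
If $\rho<\infty$, then \eqref{formula} can be written as
$$|K|-\Delta_\L(K)=\rho+\inf_Z\big[|K|-\Delta_Z(K)-\rho(\L\cap Z)\big].$$
The bracket vanishes for $Z=\emptyset$. Hence 3) is equivalent to
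\begin{equation}\label{rank}
|K|-\Delta_\L(K)=\rho ,
\end{equation}
and if 3) fails, then $|K|-\Delta_\L(K)<\rho$. The last conclusion also holds if $\rho=\infty$. For a trivial tail, 3) reduces to the case $Z=\R^d$, which says that $\rho\leqslant|K|$.

\ms\no I) Suppose that \eqref{rank} holds. Let $V$ be the closed span of the vectors
$$v_\l=\big(\delta_\l,\ \widehat{1_Ke_\l}\big)\in\ell^2(\L)\oplus L^2(\R^d),\qquad\l\in\L .$$
By lemma \ref{family}, $\dim V\leqslant\rho$. The projection $\pi$ onto the second summand maps $V$ onto a dense subspace of $PW_K\ominus N_K(\L)$, whose dimension is $\rho$ by \eqref{rank}. By lemma \ref{dimension}, $\pi$ is almost surely injective on $V$.

Let $\nu=\sum c_\l\delta_\l$ be a finite measure with $\hat\nu=0$ on $K$. The series $\sum\overline{c_\l}\,v_\l$ converges absolutely, and its sum is $(\bar c,0)$. Hence $c=0$. This proves 2), and 2) obviously implies 1).

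\ms\no II) Suppose that $|K|-\Delta_\L(K)<\rho$. By \eqref{lip}, the same inequality holds for $U=K+B_\e$ if $\e>0$ is small. Put
$$a(x)=\frac1{1+\sigma(x+B_2)},\qquad\sigma'=a\sigma .$$
The stationary measure $\sigma'$ has support $\L$ and gives mass at most one to every ball of radius one. By the Plancherel--P\'olya inequality, the restriction map $PW_U\to L^2(\sigma')$ is bounded. It is covariant, and its kernel is $N_U(\L)$. The closure of its range therefore has dimension
$$|U|-\Delta_\L(U)<\rho=\dim L^2(\sigma').$$
By ergodicity, almost surely there is a nonzero $f\in L^2(\sigma')$ such that
\begin{equation}\label{annih}
\int gf\,d\sigma'=0\qquad\text{for all }g\in PW_U .
\end{equation}

We now use the multiplier theorem, due to Beurling and Malliavin \cite{BM1} for $d=1$ and to Vasilyev \cite{Vas} for $d\geqslant2$. It states that if $W\geqslant0$ is Lipschitz and $\int_0^\infty W(t)(1+t^2)^{-1}dt<\infty$, then for every $\e>0$ there is a nonzero $m\in PW_{B_\e}$ with $|m(x)|\leqslant e^{-W(|x|)}$. After a translation of $m$ we may assume that $mf\ne0$ in $L^2(\sigma')$ and $|m(x)|\leqslant Ce^{-W(|x|)}$.

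Put $h=mfa\,e^{W(|x|)}$, so that $h\mu=mf\sigma'$. Then $h$ is a nonzero element of $L^2(\mu)$, because
$$\int|h|^2d\mu\leqslant C^2\int|f|^2d\sigma'.$$
For $t\in K$ the function $\overline{e_t}\,m$ belongs to $PW_U$. By \eqref{annih}, $h$ is orthogonal to $\EE_K$. \hfill$\square$

\subsection{Proof of theorem \ref{past}}
For a subset $\L_0$ of $\Z$ we put $\L=\L_0+u$, as in theorem \ref{lattice}. If $|S|>\rho$, then the whole system $\EE_\L$ is incomplete by theorem \ref{main}.

Let $|S|<\rho$, and choose the numbers $t_k$ so that $|S^+|<\rho$ in \eqref{Spm}. Define
$$Z=\{x\ |\ e_x\in[\L\cap(-\infty,t)]_\mu\text{ for all }t\in\R\}.$$
As in lemma \ref{base}, this is a stationary set, and it is measurable with respect to the left tail. In the continuous case it is therefore $\R$ or $\emptyset$. In the discrete case it either contains $\Z+u$ or misses it. In both cases the first alternative gives the required completeness.

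In the second alternative $Z\cap\L=\emptyset$. Then for each $\l\in\L$ there is $t<\l$ with $e_\l\notin[\L\cap(-\infty,t)]_\mu$. Since $\L\cap[t,\l)$ is finite, lemma \ref{multiply} gives
$$e_\l\notin[\L\cap(-\infty,\l)]_{\mu^*}.$$
By lemma \ref{family}, there is a covariant isometry from $\ell^2(\L)$ into $L^2(\mu^*)$. Its singular component vanishes by lemma \ref{singular}. The density of $\mu^*$ is carried by $S^+$, so by \eqref{J} we get a covariant isometry from $\ell^2(\L)$ into $PW_{S^+}$. Then $\rho\leqslant|S^+|$, a contradiction. \hfill$\square$

\subsection{Proof of theorem \ref{individual}}
Suppose that $\EE_X$ is incomplete in $C(K)$. Then there is a nonzero measure $\nu$ on $K$, of total variation at most one, such that $f=\hat\nu$ vanishes on $X$. The function $f$ is entire and $|f(z)|\leqslant e^{A|\Im z|}$ for some $A$. Fix $\e>0$ with $K+[-2\e,2\e]^d\subset U$. In this proof $k_X$ refers to the spectrum $U$.

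\ms\no I) Choose $y\in\R^d$ with $f(y)\ne0$. For a small $b>0$, the numbers $|f(y+ibv)|$ are bounded below uniformly over unit vectors $v\in\R^d$. The Poisson inequality in the upper half-plane, applied to $\zeta\mapsto f(y+\zeta v)$, gives
$$\int_\R\frac{\log(1/|f(y+sv)|)}{b^2+s^2}\,ds\leqslant C$$
with $C$ independent of $v$. Integrating over $v$, we find that
$$\int_{\R^d}\frac{\log(1/|f(x)|)}{(1+|x|)^{d+1}}\,dx<\infty .$$
The cubes $Q_n$ are disjoint and form a long sequence. Hence, along a subsequence,
\begin{equation}\label{tame}
\int_{Q_n}\log(1/|f|)\,dx=o(r_n^{d+1}).
\end{equation}

\ms\no II) Fix a large $n$ from this subsequence and choose coordinates in which $Q_n=[-r/2,r/2]^d$. Let $\kappa>0$ be a small constant, depending only on $d$. Put $M=\lfloor\e r\rfloor$, $m=\lfloor\kappa M\rfloor$ and
$$\psi(x)=\prod_{j=1}^d\left(\frac{\sin(2\pi x_j/r)}{2\pi x_j/r}\right)^M,\qquad p(x)=\sum_{l\in\{0,\dots,m\}^d}a_l\,e^{-2\pi i\,l\cdot x/(\kappa r)} .$$
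The functions $g=f\psi p$ form a subspace of $N_U(X)$ of linear dimension $(m+1)^d$. We claim that each of them has at least half of its squared norm on $Q_n$.

Normalize $p$ by $\sum|a_l|=1$. Outside $Q_n$ we have $|g(x)|\leqslant(r/(2\pi|x|_\infty))^M$, and therefore
$$\int_{\R^d\sm Q_n}|g|^2\leqslant C_d\,r^d\pi^{-2M}.$$
The cube $\kappa Q_n$ is a period cell of $p$. By Mahler's inequality \cite{Mahler}, the sum of the moduli of the coefficients of a polynomial of degree at most $m$ in each of $d$ variables is at most $2^{dm}$ times its geometric mean on the torus. Thus the mean of $\log|p|$ over $\kappa Q_n$ is at least $-dm\log2$. On the same cube $\log|\psi|\geqslant-d\pi^2\kappa^2M$, and the mean of $\log|f|$ is $o(r)$ by \eqref{tame}. If $\kappa$ is small and $n$ is large, Jensen's inequality gives
$$\int_{Q_n}|g|^2\geqslant(\kappa r)^de^{-M}\geqslant C_d\,r^d\pi^{-2M}.$$
This proves the claim. Summing over an orthonormal basis of the subspace, we obtain
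\begin{equation}\label{trace}
\frac1{|Q_n|}\int_{Q_n}k_X(x)\,dx\geqslant\frac{(m+1)^d}{2r^d}\geqslant c>0,
\end{equation}
where $c$ does not depend on $n$.

\ms\no III) The function $Y\mapsto k_Y(0)$ is bounded by $|U|$ and is upper semicontinuous on the space of closed sets. Indeed, let $Y_j\to Y$, and let $g_j\in N_U(Y_j)$ have norms at most one. A subsequence of $g_j$ converges locally uniformly to some $g\in PW_U$ of norm at most one. Every point of $Y$ is a limit of points of $Y_j$, so $g\in N_U(Y)$.

Since $k_X(x)=k_{X-x}(0)$, convergence in law and \eqref{trace} give
$$\Delta_\L(U)=\E\,k_\L(0)\geqslant c>0,$$
which contradicts the hypothesis. The last statement of the theorem follows from theorem \ref{trivial}, applied to a neighborhood $U$ with $|U|\leqslant\rho$. \hfill$\square$

\end{document}
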